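\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\sM}{\sqrt{M}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}

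\title{\bf Stability and Time Decay of the Screened Vlasov-Poisson-Boltzmann
System in $\R^3$, Uniformly in the Collision Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The screened Vlasov-Poisson-Boltzmann system models ions which collide at a
frequency $\nu$ and interact through a Debye-shielded electric field. We study
the stability of the Maxwellian over $\R^3$ when $\nu$ is arbitrarily small.
For hard potentials with angular cutoff, we prove global existence and Landau
damping for Sobolev perturbations whose size does not depend on $\nu\in[0,1]$.
For integrable data, the density and the field decay in $L^2$ like $\ell^{-3/2}$
and $\ell^{-5/2}$, where $\ell=(1+t)(1+\nu t)^{-1/2}$. These rates connect free
streaming to diffusion. The solution stays close to the collisionless one as
long as $\nu t$ is small. In the linearized case, the proof constructs a
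Lyapunov functional at each frequency, whose free energy part dissipates the
velocity moments at a rate independent of $\nu$. In the nonlinear case, this
functional is combined with Galilean vector fields and the H-theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider one species of ions in a background of electrons which screen the
Coulomb force. The number density $F(t,x,v)\ge0$ of ions with position
$x\in\R^3$ and velocity $v\in\R^3$ solves the screened
Vlasov-Poisson-Boltzmann (VPB) system
\begin{gather}
\pa_tF+v\cdot\na_xF-\na_x\phi\cdot\na_vF=\nu\,Q(F,F),\label{vpb1}\\
\phi-\Delta_x\phi=\rho:=\int_{\R^3}F\,dv-1,\label{vpb2}
\end{gather}
with $F(0)=F_0$. The parameter $\nu\in[0,1]$ is the collision frequency, and
\begin{gather*}
Q(F,G)=Q_+(F,G)-Q_-(F,G)
=\int_{\R^3\times S^2}|v-v_*|^\gamma q(\cos\vartheta)\,
\{F(v')G(v_*')-F(v)G(v_*)\}\,d\omega\,dv_*,\\
v'=v-[(v-v_*)\cdot\omega]\omega,\qquad v_*'=v_*+[(v-v_*)\cdot\omega]\omega,
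\qquad \cos\vartheta=\omega\cdot\frac{v-v_*}{|v-v_*|}.
\end{gather*}
We assume that $0\le\gamma\le1$, that $q$ is even, and that $0<q(s)\le C|s|$
for $s\neq0$. This covers hard spheres and all hard potentials with Grad's
cutoff. The system has the stationary solution $F=M$, $\phi=0$, where
$M=(2\pi)^{-3/2}e^{-|v|^2/2}$.

Stability of $M$ is understood in two separate regimes. For fixed $\nu>0$,
collisions dominate a perturbation that is small compared with a power of
$\nu$. For $\nu=0$, the field is damped by phase mixing. In a hot plasma $\nu$
is positive but tiny, so one needs a theory in which the admissible
perturbations do not shrink as $\nu\to0$. This paper provides one. We write
$F=M+\sM f$ and set
\[
\|f\|_{\CH^N}=\sum_{|a|+|b|+|c|\le N}\|v^c\pa_x^a\pa_v^bf\|_{L^2_{x,v}},\qquad
\theta=\frac1{1+\nu t},\qquad \tau=\frac{1+t}{1+\nu t},\qquad
\ell=\frac{1+t}{\sqrt{1+\nu t}}.
\]
Let $P$ be the orthogonal projection of $L^2_v$ onto the span of $\sM$,
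$v_j\sM$ and $|v|^2\sM$. Further notations are collected at the end of this
section.

\begin{theorem}\label{thm.main}
Let $N\ge5$. There are constants $\eps_0,c,C>0$, independent of $\nu\in[0,1]$,
with the following property. If $F_0=M+\sM f_0\ge0$ and
$\eps:=\|f_0\|_{\CH^N}\le\eps_0$, then \eqref{vpb1}-\eqref{vpb2} has a unique
global solution $F=M+\sM f\ge0$ with $f\in C([0,\infty);\CH^N)$. For all
$t\ge0$,
\begin{gather}
\|f(t)\|_{H^{N-1}_xL^2_v}\le C\eps,\qquad
\|\na_x^i(\rho,\phi)(t)\|\le C\eps\,\tau^{-i}\quad(0\le i\le N-1),\label{main1}\\
\|\na_x^i(\rho,\phi)(t)\|_{L^\infty}\le C\eps\,\tau^{-\frac32-i}
\quad(0\le i\le N-3).\label{main2}
\end{gather}
Moreover, the following statements hold.

\medskip
\noindent{\rm(i) Time decay.} Let $N\ge12$ and suppose that
\[
\eps_1:=\eps+\sum_{|a|+|b|+|c|\le3}\|v^c\pa_x^a\pa_v^bf_0\|_{L^2_vL^1_x}
\le\eps_0 .
\]
Then
\begin{gather}
\|f(t)\|_{H^{N-1}_xL^2_v}\le
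C\eps_1\big\{e^{-c\nu t}+\nu^{\frac32}(1+\nu t)^{-\frac34}\big\},\label{main3}\\
\|Pf(t)\|\le C\eps_1\ell^{-\frac32},\qquad
\|\na_xPf(t)\|+\|\na_x\phi(t)\|\le C\eps_1\ell^{-\frac52}.\label{main4}
\end{gather}

\noindent{\rm(ii) Collisionless limit.} Let $(f^\nu,\phi^\nu)$ denote the
solution with parameter $\nu$ and fixed data $f_0$. Then
\begin{equation}\label{main5}
\|f^\nu(t)-f^0(t)\|\le C\eps\,\nu t\quad(\nu t\le1),\qquad
\sup_{t\ge0}\|\na_x\phi^\nu(t)-\na_x\phi^0(t)\|\le C\eps\sqrt\nu .
\end{equation}
\end{theorem}

\begin{remark}
To our knowledge, this is the first global stability result near a Maxwellian
for a model with both a self-consistent field and collisions in which the data
have finite regularity and a size independent of $\nu$. Apart from statement
{\rm(i)}, no spatial localization beyond square integrability is required.
\end{remark}

\begin{remark}
For $t\le1/\nu$ one has $\ell\sim1+t$, and \eqref{main4} gives the rates of free
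transport. For $t\ge1/\nu$ one has $\ell\sim\sqrt{t/\nu}$, and \eqref{main4}
gives the rates of the heat equation with diffusivity $1/\nu$. In both ranges
there is no loss relative to the linear estimate in Theorem \ref{thm.lin}. We
do not prove lower bounds.
\end{remark}

\begin{remark}
Screening is essential in our proof. For the Coulomb force, Langmuir waves of
small frequency are very weakly damped \cite{GS}, and Lemma \ref{lem.kato} is
not uniform as $k\to0$. We make no claim in that case.
\end{remark}

For fixed $\nu>0$, the perturbative theory of the VPB system began with Guo
\cite{Guo02} on the torus. Over $\R^3$, Duan and Strain \cite{DS} found the
optimal decay rates for hard spheres, and Duan, Yang and Zhao \cite{DYZ} treated
hard potentials. These works concern the Coulomb force. They control the field
terms by the collisional dissipation, which disappears as $\nu\to0$.

For $\nu=0$, Mouhot and Villani \cite{MV} proved nonlinear Landau damping on the
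torus for analytic and Gevrey data. For the screened system over $\R^3$,
Bedrossian, Masmoudi and Mouhot \cite{BMM} showed that finite regularity
suffices, and Han-Kwan, Nguyen and Rousset \cite{HNR} gave a Lagrangian proof
for rougher data. These two papers allow general Penrose-stable equilibria and
assume that the data are integrable in $x$.

The weakly collisional regime has mainly been studied on the torus. Tristani
\cite{Tr} considered the linearized problem. Sobolev perturbations of size
$\nu^{1/3}$ were treated by Bedrossian \cite{Be} for Fokker-Planck collisions,
and by Chaturvedi, Luk and Nguyen \cite{CLN} for the Landau operator. Bedrossian,
Zhao and Zi \cite{BZZ} reached a size independent of $\nu$ for Fokker-Planck
collisions and Gevrey data. Over the whole space, Bedrossian, Coti Zelati and
Dolce \cite{BCD} proved stability, uniformly in $\nu$, for the non-cutoff
Boltzmann and Landau equations without a field. The closest results to ours are
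thus \cite{BMM}, which has no collisions, and \cite{BCD}, which has no field.

Our method develops the key idea of \cite{DS}, which is in the tradition of
Kawashima \cite{Ka}. At each time $t$ and frequency $k$, one adds to the natural
energy a small \emph{free energy functional} whose derivative dissipates the
macroscopic moments. The resulting Lyapunov inequality tolerates a source, so it
can be combined with nonlinear energy estimates. The free energy of \cite{DS} is
paid for by collisions and yields a rate at most of order $\nu$. We use it only
for $|k|\lesssim\nu$. The main new ingredient is the functional \eqref{def.I},
which records the moments that the collisionless linearized flow would have had
in the past, with memory $1/\nu$. It yields the rate $|k|/\lr k$ for every
$\nu$, it costs only $O(\nu)$ in the presence of collisions, and it loses no
derivative against the Vlasov nonlinearity.

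Several other tools are borrowed. The bound on this functional is a smoothing
estimate in the sense of Kato \cite{Kato}, and it rests on the criterion of
Penrose \cite{Pe}. The quantity it dissipates is close to the density norm of
\cite{BMM}. The vector field $t\na_x+\na_v$ and its dispersive inequality are
used as in \cite{Sm,CLN}, with a time weight of the kind found in \cite{BCD}.
The weight $e^\phi$ comes from Guo \cite{Guo12}, and the use of the entropy to
bound the lowest norm follows \cite{Guo10}.

Section \ref{sec.mm} reformulates the problem and introduces the vector fields.
Section \ref{sec.lin} constructs the Lyapunov functional and proves our second
main result, Theorem \ref{thm.lin}, on the linearized system with a source.
Theorem \ref{thm.main} is proved in Section \ref{sec.nl}. Local existence is
given in the appendix.

\medskip
\noindent{\bf Notations.} The positive constants $c$ and $C$ may change from line
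to line. They never depend on $\nu$, $t$ or $k$. We write
$\lr y=(1+|y|^2)^{1/2}$ and $w=\lr v^\gamma$. The inner product and norm of
$L^2_v$ are $\lr{g,h}=\int g\bar h\,dv$ and $|g|_0$. The norm of $L^2_x$ or
$L^2_{x,v}$ is $\|\cdot\|$, and $\|g\|_{\infty,2}=\|g\|_{L^\infty_xL^2_v}$. The
unitary Fourier transform in $x$ is $\hat g(k)$, and we always take $k\ne0$.
When $\nu=0$, terms carrying a factor $\nu$ are absent.

\section{Macro-micro decomposition and vector fields}\label{sec.mm}

Put
\begin{gather*}
\CT=\pa_t+v\cdot\na_x,\qquad \D=\na_v-\tfrac v2,\qquad
\rho_g=\lr{g,\sM},\qquad \phi_g=(1-\Delta_x)^{-1}\rho_g,\\
\Ga_\pm(g,h)=M^{-\frac12}Q_\pm(\sM g,\sM h),\qquad \Ga=\Ga_+-\Ga_-,\qquad
Lg=\Ga(\sM,g)+\Ga(g,\sM).
\end{gather*}
Since $\na_v(\sM g)=\sM\,\D g$, the system \eqref{vpb1}-\eqref{vpb2} becomes
\begin{gather}
\CT f+\na_x\phi_f\cdot v\sM=\nu Lf+G,\label{eq.f}\\
G=\na_x\phi\cdot\D f+\nu\Ga(f,f),\qquad \phi=\phi_f.\label{eq.G}
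\end{gather}
We call $Pf$ the macroscopic part of $f$ and $(I-P)f$ the microscopic part.

We recall some classical facts \cite{Grad,CIP}. The operator $L$ is symmetric,
$LP=0$, and
\begin{equation}\label{coer}
-\lr{Lg,g}\ge c\,|w^{\frac12}(I-P)g|_0^2.
\end{equation}
Also $P\Ga(g,g)=0$ and $\rho_{\Ga(g,h)}=0$. For $s=0$ and $s=\frac12$,
\begin{equation}\label{bil}
|w^{-s}\Ga_\pm(g,h)|_0\le C\big(|w^{1-s}g|_0|h|_0+|g|_0|w^{1-s}h|_0\big).
\end{equation}
For $\Ga_-$ this is immediate. For $\Ga_+$, use
$|\Ga_+(g,h)|^2\le Cw^2\iint|g(v')h(v_*')|^2d\omega\,dv_*$, the bound
$w(v)\le w(v')+w(v_*')$, and the change of variables $(v,v_*)\mapsto(v',v_*')$.

The operators $-\D_j$ are the creation operators of the harmonic oscillator with
ground state $\sM$. They commute with each other, and expansion in Hermite
functions gives
\begin{equation}\label{herm}
\sum_{|b|\le n}|\D^bg|_0\sim\sum_{|b|+|c|\le n}|v^c\pa_v^bg|_0.
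\end{equation}
The function $\tau$ is nondecreasing, and
\begin{equation}\label{tau}
\tau\ge1,\qquad \nu\tau\le1,\qquad \min\Big\{1+t,\frac1\nu\Big\}\le2\tau,\qquad
\frac1\tau\le\nu+\frac1{1+t}\le2\nu+\frac{\tau'}\tau .
\end{equation}

Let $\de\in(0,1]$ be a constant, to be fixed in Lemma \ref{lem.lyap}. We use the
nine commuting operators
\begin{equation}\label{def.X}
X_1=\de\na_x,\qquad
X_2=\de\theta\{(1+t)\na_x+\D\}=\de(\tau\na_x+\theta\D),\qquad
X_3=\de^2\nu\D.
\end{equation}
For $\al=(\al^1,\al^2,\al^3)\in(\mathbb N^3)^3$, put
$X^\al=X_1^{\al^1}X_2^{\al^2}X_3^{\al^3}$ and
\[
|g|_m^2=\sum_{|\al|\le m}|X^\al g|_0^2,\qquad
|g|_{m,\pm}^2=\sum_{|\al|\le m}|w^{\pm\frac12}X^\al g|_0^2 .
\]
Their integrals in $x$ are denoted by $\|g\|_m^2$ and $\|g\|_{m,\pm}^2$. All
these norms depend on $t$. At a fixed frequency $k$ we use the same notations
with $\na_x$ replaced by $ik$.

Let $X$ be one of the nine operators. Since $\rho_{\D g}=0$, and since $Q_\pm$
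are invariant under translations in $v$,
\begin{equation}\label{leib}
X(\na_x\phi_g\,h)=\na_x\phi_{Xg}\,h+\na_x\phi_g\,Xh,\qquad
X\Ga_\pm(g,h)=\Ga_\pm(Xg,h)+\Ga_\pm(g,Xh).
\end{equation}
Moreover $[\CT,X_1]=0$, $[\CT,X_2]=-\nu\theta X_2$ and $[\CT,X_3]=-\de\nu X_1$.
Hence, if $f$ solves \eqref{eq.f} with any source $G$, then $g_\al=X^\al f$
satisfies
\begin{equation}\label{eq.g}
\CT g_\al+|\al^2|\nu\theta g_\al+\na_x\phi_{g_\al}\cdot v\sM
=\nu Lg_\al+S_\al+\nu S'_\al+X^\al G.
\end{equation}
Here, with $e^i_j$ the unit multi-indices,
\begin{align*}
S_\al&=\sum_{\be<\al}\binom\al\be\na_x\phi_{g_\be}\cdot\D X^{\al-\be}\sM,\\
S'_\al&=\sum_{\be<\al}\binom\al\be
\big\{\Ga(X^{\al-\be}\sM,g_\be)+\Ga(g_\be,X^{\al-\be}\sM)\big\}
-\de\sum_j\al^3_j\,g_{\al-e^3_j+e^1_j}.
\end{align*}

Let $\Pi$ be the orthogonal projection of $L^2_v$ onto
$\{p\sM:\ p\text{ is a polynomial of degree}\le N+1\}$.

\begin{lemma}\label{lem.mom}
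Let $0\le m\le N$, and let $\Pi'$ be $P$ or $\Pi$. At each frequency $k$, with
constants independent of $\de$,
\begin{equation}\label{mom}
\sum_{|\al|\le m}|\Pi'X^\al h|_0\le C\lr{\de\tau k}^m|\Pi'h|_0
\le C\sum_{|b|\le m}|\Pi'X_2^bh|_0 .
\end{equation}
For $|\al|\le m$ we have $\hat S_\al=\Pi\hat S_\al$ and
\begin{equation}\label{Sbound}
|\hat S_\al|_0\le C\de\frac{|k|}{\lr k}\lr{\de\tau k}^m|\Pi\hat f|_0,\qquad
|\hat S'_\al|_{0,-}\le C\de|\hat f|_{m,+},\qquad
|L\hat f|_{m,-}\le C|\hat f|_{m,+}.
\end{equation}
\end{lemma}

\begin{proof}
The adjoint of $\D_j$ satisfies $\D_j^*(p\sM)=-(\pa_jp)\sM$, so it preserves the
range of $\Pi'$. Thus $\Pi'\D_j=\Pi'\D_j\Pi'$ is bounded. The first inequality in
\eqref{mom} follows by expanding $X^\al$. The second follows by expanding
$(i\de\tau k)^b=(X_2-\de\theta\D)^b$. For $\be<\al$, the function
$X^{\al-\be}\sM$ is $\sM$ times a polynomial of degree at most $N$ whose
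coefficients are $O(\de)$. Now \eqref{Sbound} follows from \eqref{mom},
\eqref{bil} and \eqref{leib}.
\end{proof}

The constants in the next lemma depend on $\de$. It is used only after $\de$
has been fixed.

\begin{lemma}\label{lem.disp}
Each $\D_j$ is a linear combination of the operators \eqref{def.X}, with
coefficients that depend only on $t$ and are bounded by $C\tau$. Furthermore,
\begin{gather}
\|\lr vg\|\le C\min\{\tau,\theta^{-1}\}\|g\|_1,\label{wt}\\
\|g\|_{\infty,2}\le C\tau^{-\frac32}\|g\|_2,\qquad
\|w^{\frac12}g\|_{\infty,2}\le C\tau^{-\frac32}\|g\|_{2,+},\label{KS}\\
\|\na_x^i(\rho_g,\phi_g)\|\le C\tau^{-i}\|g\|_i,\qquad
\|\na_x^i(\rho_g,\phi_g)\|_{L^\infty}\le C\tau^{-\frac32-i}\|g\|_{i+2}.\label{dens}
\end{gather}
\end{lemma}

\begin{proof}
If $\nu t\le1$, write $\de\D=\theta^{-1}X_2-(1+t)X_1$. If $\nu t>1$, write
$\de^2\D=\nu^{-1}X_3$. This proves the first assertion.

Let $\tilde g(y,v)=g(y+(1+t)v,v)$. Under this measure-preserving change of
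variables, $X_2$ becomes $\de\theta\D$. So \eqref{herm} gives
$\|\lr v\tilde g\|\le C\theta^{-1}\|g\|_1$ and
$\|\na_v^2\tilde g\|\le C\theta^{-2}\|g\|_2$. The first assertion and
\eqref{herm} also give $\|\lr vg\|\le C\tau\|g\|_1$, and \eqref{wt} follows.
Next, by the Gagliardo-Nirenberg inequality in $v$,
\begin{align*}
\int|g(x,v)|^2dv&=\frac1{(1+t)^3}\int\Big|\tilde g\Big(y,\frac{x-y}{1+t}\Big)\Big|^2dy
\le\frac1{(1+t)^3}\int\|\tilde g(y,\cdot)\|_{L^\infty_v}^2dy\\
&\le\frac C{(1+t)^3}\|\tilde g\|^{\frac12}\|\na_v^2\tilde g\|^{\frac32}
\le C\tau^{-3}\|g\|_2^2 .
\end{align*}
Since $\|w^{1/2}g\|_2\le C\|g\|_{2,+}$, this proves \eqref{KS}. Finally,
$(\de\tau)^{|a|}\pa_x^a\rho_g=\rho_{X_2^ag}$, and $(1-\Delta_x)^{-1}$ is
convolution with the integrable kernel $e^{-|x|}/(4\pi|x|)$. This gives
\eqref{dens}.
\end{proof}

\section{The linearized system}\label{sec.lin}

In this section $f$ solves \eqref{eq.f} with a given source $G$. At frequency
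$k$ the equation reads
\begin{equation}\label{eq.k}
\pa_t\hat f+A\hat f=\nu L\hat f+\hat G,\qquad
Ah=ik\cdot v\,\big(h+\lr k^{-2}\rho_h\sM\big).
\end{equation}

\begin{theorem}\label{thm.lin}
Let $0\le m\le N$ and $G=G_1+\nu G_2$ with $PG_2=0$. There is $c>0$ such that,
with $r=c\min\{\nu,|k|^2/\nu\}$ {\rm(}and $r=0$ if $\nu=0${\rm)},
\begin{multline}\label{lin}
\lr{\tau k}^m|P\hat f(t,k)|_0\le Ce^{-rt}|\hat f_0(k)|_m
+C\int_0^te^{-r(t-s)}|\hat G_1(s,k)|_m\,ds\\
+C\Big(\nu\int_0^te^{-2r(t-s)}|\hat G_2(s,k)|_{m,-}^2\,ds\Big)^{\frac12},
\end{multline}
whenever the right-hand side is finite. Each norm is taken at the time at which
its argument is evaluated.
\end{theorem}

We start with the collisionless flow. The operator $A$ is a rank-one
perturbation of multiplication by $ik\cdot v$. It therefore generates a group on
$L^2_v$ and on $w^{1/2}L^2_v$.

\begin{lemma}\label{lem.kato}
For every nonincreasing function $\mu\ge0$ on $[0,t]$,
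\begin{gather}
\int_0^t\mu(\si)|\Pi e^{\si A}h|_0^2\,d\si
\le C\int_0^t\mu(\si)|\Pi e^{i\si k\cdot v}h|_0^2\,d\si,\label{kato1}\\
|k|\int_\R|\Pi e^{i\si k\cdot v}h|_0^2\,d\si\le C|h|_{0,-}^2.\label{kato2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\psi=p\sM$ with $p$ a real polynomial. Apply Plancherel's theorem in the
direction of $k$, and the Cauchy-Schwarz inequality on the orthogonal planes:
\[
|k|\int_\R|\lr{e^{i\si k\cdot v}h,\psi}|^2d\si
=2\pi\int_\R\Big|\int_{v\cdot k=y|k|}h\psi\Big|^2dy\le C|h|_{0,-}^2.
\]
This proves \eqref{kato2}.

A nonincreasing weight is a superposition of indicator functions of intervals
$[0,T]$. So it suffices to prove \eqref{kato1} for $\mu=1$ and all $t$. Let
$\varrho(\si)=\lr{e^{\si A}h,\sM}$ and
$\varrho_0(\si)=\lr{e^{i\si k\cdot v}h,\sM}$. Duhamel's formula gives
\begin{equation}\label{duh}
e^{\si A}h=e^{i\si k\cdot v}h
+\lr k^{-2}\int_0^\si e^{i(\si-s)k\cdot v}\,ik\cdot v\sM\,\varrho(s)\,ds,
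\end{equation}
and hence
\[
\varrho(\si)+\lr k^{-2}\int_0^\si(\si-s)|k|^2e^{-(\si-s)^2|k|^2/2}\varrho(s)\,ds
=\varrho_0(\si).
\]
The symbol of this Volterra equation is $1+\lr k^{-2}\chi(z/|k|)$, where
\[
\chi(z)=\int_0^\infty se^{-s^2/2-zs}ds
=\frac1{\sqrt{2\pi}}\int_\R\frac{y^2e^{-y^2/2}}{z^2+y^2}\,dy
\qquad(\re z>0).
\]
For $\re z>0$, the second formula shows that $\chi(z)$ is real only if $z$ is
real, and then $\chi(z)>0$. On the imaginary axis,
$\mathrm{Im}\,\chi(iy)=-\sqrt{\pi/2}\,ye^{-y^2/2}$ and $\chi(0)=1$. Thus $\chi$
takes no negative value on $\{\re z\ge0\}$. It is continuous there and vanishes
at infinity. By compactness, $|1+a\chi(z)|\ge c$ for all $a\in[0,1]$ and
$\re z\ge0$.

Replace $\varrho_0$ by zero after time $t$, which does not change $\varrho$ on
$[0,t]$. The Paley-Wiener theorem then gives
$\|\varrho\|_{L^2(0,t)}\le C\|\varrho_0\|_{L^2(0,t)}$. Finally,
\[
|\Pi(e^{i\si k\cdot v}k\cdot v\sM)|_0\le C|k|e^{-\si^2|k|^2/4},
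\]
whose integral in $\si$ is bounded uniformly in $k$. Now \eqref{kato1} follows
from \eqref{duh} and Young's inequality.
\end{proof}

The free energy functional is the nonnegative Hermitian form
\begin{equation}\label{def.I}
I_m[g,h]=|k|\int_0^te^{-\nu(t-s)}\lr{\de\tau(s)k}^{2m}
\lr{\Pi e^{(t-s)A}g,\Pi e^{(t-s)A}h}\,ds .
\end{equation}
We write $I_m[h]=I_m[h,h]$.

\begin{lemma}\label{lem.free}
For $0\le m\le N$, with constants independent of $\de$,
\begin{equation}\label{Ibound}
I_m[h]\le C|h|_{m,-}^2,\qquad I_m[\D_jh]\le C\tau^2\lr k^2|h|_m^2 .
\end{equation}
For a solution of \eqref{eq.k},
\begin{equation}\label{Ider}
\pa_tI_m[\hat f]=|k|\lr{\de\tau k}^{2m}|\Pi\hat f|_0^2-\nu I_m[\hat f]
+2\re I_m[\hat f,\nu L\hat f+\hat G].
\end{equation}
\end{lemma}

\begin{proof}
The identity \eqref{Ider} follows from
$\pa_t\{e^{(t-s)A}\hat f(t)\}=e^{(t-s)A}(\nu L\hat f+\hat G)$.

To prove \eqref{Ibound}, put $\si=t-s$. The weight
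$e^{-\nu\si}\lr{\de\tau(t-\si)k}^{2m}$ is nonincreasing in $\si$. By
\eqref{kato1}, we may replace $e^{\si A}$ by $e^{i\si k\cdot v}$ in $I_m[h]$.
We have
\[
X_2(s)\,e^{i\si k\cdot v}=\frac{\theta(s)}{\theta(t)}\,e^{i\si k\cdot v}X_2(t),
\qquad \frac{\theta(s)}{\theta(t)}\le1+\nu\si .
\]
So \eqref{mom}, applied at time $s$, gives
\begin{equation}\label{shift}
\lr{\de\tau(s)k}^m|\Pi e^{i\si k\cdot v}h|_0
\le C(1+\nu\si)^m\sum_{|b|\le m}|\Pi e^{i\si k\cdot v}X_2(t)^bh|_0 .
\end{equation}
The powers of $1+\nu\si$ are absorbed by $e^{-\nu\si}$, and \eqref{kato2} yields
the first bound. For the second, the identity
$e^{i\si k\cdot v}\D_j=(\D_j-i\si k_j)e^{i\si k\cdot v}$ gives
\[
|\Pi e^{i\si k\cdot v}\D_jh|_0\le C(1+\si|k|)\,|\Pi e^{i\si k\cdot v}h|_0 .
\]
By \eqref{tau}, $\si e^{-\nu\si/4}\le C\tau(t)$ for $0\le\si\le t$. We conclude
again by \eqref{shift} and \eqref{kato2}.
\end{proof}

Let $(g,h)_k=\lr{g,h}+\lr k^{-2}\rho_g\bar\rho_h$. For this inner product,
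$\re(g,Ag)_k=0$ and $(g,Lg)_k=\lr{g,Lg}$. Define
\begin{gather*}
E_m=\sum_{|\al|\le m}(\hat g_\al,\hat g_\al)_k-\frac\kappa{\lr k}I_m[\hat f],\\
K_m=\frac{|k|}{\lr k}\lr{\de\tau k}^{2m}|\Pi\hat f|_0^2,\qquad
D_m=\nu|\hat f|_{m,+}^2+K_m .
\end{gather*}

\begin{lemma}\label{lem.lyap}
There are constants $k_0\ge1$ and $\kappa,\de\in(0,1]$ such that, for
$0\le m\le N$, one has $\frac34|\hat f|_m^2\le E_m\le2|\hat f|_m^2$ and
\begin{equation}\label{lyap}
\pa_tE_m+cD_m\le C\nu\one_{|k|\le k_0\nu}|P\hat f|_0^2
+2\sum_{|\al|\le m}\re(\hat g_\al,X^\al\hat G)_k
+\frac{2\kappa}{\lr k}\big|I_m[\hat f,\hat G]\big| .
\end{equation}
\end{lemma}

\begin{proof}
All constants in this proof are independent of $\de$. The equivalence follows
from \eqref{Ibound} when $\kappa$ is small. Put
\[
V=\sum_{|\al|\le m}|(I-P)\hat g_\al|_{0,+}^2,\qquad
U=\lr{\de\tau k}^{2m}|P\hat f|_0^2 .
\]
By \eqref{mom}, $|\hat f|_{m,+}^2\le C(V+U)$.

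Pair the Fourier transform of \eqref{eq.g} with $\hat g_\al$ in
$(\cdot,\cdot)_k$. The term $|\al^2|\nu\theta\hat g_\al$ has a good sign. By
Lemma \ref{lem.mom},
\[
|(\hat g_\al,\hat S_\al)_k|\le C|\Pi\hat g_\al|_0|\hat S_\al|_0\le C\de K_m,
\qquad \nu|(\hat g_\al,\hat S'_\al)_k|\le C\de\nu|\hat f|_{m,+}^2 .
\]
Together with \eqref{coer}, this gives
\begin{equation}\label{ly1}
\pa_t\sum_\al(\hat g_\al,\hat g_\al)_k+c\nu V
\le C\de D_m+2\sum_\al\re(\hat g_\al,X^\al\hat G)_k .
\end{equation}
Next, \eqref{Ibound} and \eqref{Sbound} imply
$I_m[\hat f]+|I_m[\hat f,L\hat f]|\le C|\hat f|_{m,+}^2$. So \eqref{Ider} gives
\begin{equation}\label{ly2}
-\frac1{\lr k}\pa_tI_m[\hat f]+K_m\le C\nu V+\frac{C_1\nu}{\lr k}U
+\frac2{\lr k}\big|I_m[\hat f,\hat G]\big| .
\end{equation}

Choose $k_0=\max\{1,2C_1\}$. If $|k|>k_0\nu$, then $C_1\nu U/\lr k\le K_m/2$.
In this case also $|k|/\lr k\ge\nu/\sqrt2$, so that $\nu U\le\sqrt2K_m$. If
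$|k|\le k_0\nu$, then $\tau|k|\le k_0$ and $U\le C|P\hat f|_0^2$. In both cases,
\[
D_m\le C\big(\nu V+K_m+\nu\one_{|k|\le k_0\nu}|P\hat f|_0^2\big).
\]
Add $\kappa$ times \eqref{ly2} to \eqref{ly1}, with $\kappa$ so small that
$C\kappa\nu V$ is absorbed. The left-hand side then controls $c\kappa D_m$, up
to the low-frequency term in \eqref{lyap}. Finally, fix $\de$ so small that
$C\de D_m$ is absorbed.
\end{proof}

From now on $k_0$, $\kappa$ and $\de$ are fixed. In the remaining range of
frequencies we adapt the free energy of \cite[Lemma 3.1]{DS}.

\begin{lemma}\label{lem.low}
Let $0<|k|\le k_0\nu$, and let $G$ be as in Theorem \ref{thm.lin}. There is a
quadratic form $E^\flat\sim|\hat f|_0^2$ such that
\begin{equation}\label{low}
\pa_tE^\flat+c\frac{|k|^2}\nu E^\flat
\le C|\hat G_1|_0|\hat f|_0+C\nu|\hat G_2|_{0,-}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $h=\hat f$, $h^\perp=(I-P)h$, $n=k/|k|$ and
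$Ph=\{a+b\cdot v+d(|v|^2-3)\}\sM$. Define
\[
J_1=\re\lr{h^\perp,\,i(n\cdot v)Ph},\qquad J_2=\re\big(n\cdot b\;\overline{ia}\big),
\qquad \mathcal{O}=\nu|h^\perp|_0|h|_0+|\hat G|_{0,-}|h|_0 .
\]
Since $(I-P)(v\sM)=0$, equation \eqref{eq.k} gives
\[
\pa_th^\perp=-i|k|(I-P)(n\cdot v)Ph-i|k|(I-P)(n\cdot v)h^\perp+\nu Lh^\perp
+(I-P)\hat G,
\]
and also $|\pa_tPh|_0\le C|k||h|_0+C|\hat G|_{0,-}$. A computation of Gaussian
moments shows that
\[
|(I-P)(n\cdot v)Ph|_0^2=|b|^2+\tfrac13|n\cdot b|^2+10|d|^2 .
\]
Using $|k|\le k_0\nu$, we obtain
$\pa_tJ_1+|k|(|b|^2+|d|^2)\le C\mathcal O$. The mass and momentum equations are
\begin{align*}
\pa_ta&=-i|k|\,n\cdot b+O(|\hat G|_{0,-}),\\
\pa_t(n\cdot b)&=-i|k|\{(1+\lr k^{-2})a+2d\}+O(|k||h^\perp|_0+|\hat G|_{0,-}).
\end{align*}
They give $\pa_tJ_2+\frac12|k||a|^2\le C|k|(|b|^2+|d|^2)+C\mathcal O$. Note also
that $|k||h^\perp|_0^2\le k_0\mathcal O$. Thus $J=J_1+c'J_2$, with $c'>0$ small,
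satisfies $\pa_tJ+c|k||h|_0^2\le C\mathcal O$. Multiply by $|k|/\nu\le k_0$ and
use Young's inequality:
\[
\pa_t\Big(\frac{|k|}\nu J\Big)+c\frac{|k|^2}\nu|h|_0^2
\le C\nu|h^\perp|_0^2+C|\hat G_1|_0|h|_0+C\nu|\hat G_2|_{0,-}^2 .
\]
On the other hand, \eqref{coer} and $PG_2=0$ give
\[
\pa_t(h,h)_k+c\nu|h^\perp|_{0,+}^2\le C|\hat G_1|_0|h|_0+C\nu|\hat G_2|_{0,-}^2 .
\]
Take $E^\flat=(h,h)_k+\kappa'|k|J/\nu$ with $\kappa'>0$ small.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm.lin}.}
For $|k|>k_0\nu$, we use \eqref{Ibound} to bound the source terms in
\eqref{lyap} by
$C|\hat f|_m|\hat G_1|_m+C\nu|\hat f|_{m,+}|\hat G_2|_{m,-}$. Hence $E=E_m$
satisfies
\[
\pa_tE+2rE\le C|\hat G_1|_m\sqrt E+C\nu|\hat G_2|_{m,-}^2 .
\]
For $|k|\le k_0\nu$, the same inequality holds with $E=E^\flat$ by \eqref{low}.
In both cases $\lr{\tau k}^m|P\hat f|_0\le C\sqrt E$, by \eqref{mom} and
$\nu\tau\le1$. Multiply the inequality by $e^{2rt}$ and integrate. This gives a
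quadratic inequality for $\sup_{s\le t}e^{rs}\sqrt{E(s)}$, from which
\eqref{lin} follows. \qed

\section{The nonlinear system}\label{sec.nl}

\subsection{Energy estimates}

Let $N\ge5$, and let $f$ be a solution of \eqref{eq.f}-\eqref{eq.G} in the class
of Proposition \ref{prop.loc}. Throughout this subsection we assume that
$\|f(t)\|_{N-1}\le\eta$, where $\eta>0$ is a small constant. The equation
$\pa_t\rho+\na_x\cdot\lr{f,v\sM}=0$ holds, and the kernel of $(1-\Delta_x)^{-1}$
has an integrable gradient. So \eqref{KS} gives
\begin{equation}\label{phi}
\|\phi\|_{L^\infty}+\|\pa_t\phi\|_{L^\infty}\le C\tau^{-\frac32}\|f\|_2 .
\end{equation}
Define
\begin{gather*}
\CE_m=\int E_m\,dk+\sum_{|\al|\le m}\iint(e^\phi-1)g_\al^2\,dxdv,\\
\CD_m=\int D_m\,dk,\qquad \CK_m=\int K_m\,dk,\qquad
\CB=\int_{|k|\le k_0\nu}|P\hat f|_0^2\,dk .
\end{gather*}
For small $\eta$ we have $\CE_m\sim\|f\|_m^2$. We first estimate the nonlinear
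terms. Put
\[
R_\al=X^\al(\na_x\phi\cdot\D f)-\na_x\phi\cdot\D g_\al .
\]

\begin{lemma}\label{lem.nl}
For $m\in\{N-1,N\}$,
\begin{gather}
\|\Ga(f,f)\|_{m,-}\le C\tau^{-\frac32}\|f\|_m\|f\|_{m,+},\label{nl1}\\
\sum_{|\al|\le m}\|R_\al\|+\tau\|f\na_x\phi\|_m\le C\CR_m,\label{nl2}
\end{gather}
where
$\CR_m=\tau^{-\frac32}\|f\|_N\|f\|_m+\one_{m=N}\,\tau^{-\frac12}\|f\|_{N-1}\CK_N^{1/2}$.
\end{lemma}

\begin{proof}
Expand $X^\al\Ga(f,f)$ by \eqref{leib}. In each term, one factor has order at
most $m/2\le m-2$. Apply \eqref{bil}, and use \eqref{KS} on that factor. This
proves \eqref{nl1}.

By \eqref{leib} and the first assertion of Lemma \ref{lem.disp}, the left-hand
side of \eqref{nl2} is bounded by a sum of terms
\[
C\tau\|g_{\be'}\na_x\phi_{g_\be}\|,\qquad |\be|,|\be'|\le m,\quad
|\be|+|\be'|\le m+1 .
\]
There are three cases.

If $|\be|\le N-3$, then
$\|\na_x\phi_{g_\be}\|_{L^\infty}\le C\tau^{-5/2}\|f\|_N$ by \eqref{dens}, and
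$\|g_{\be'}\|\le\|f\|_m$.

If $N-2\le|\be|\le N-1$, then $|\be'|\le m-N+3\le m-2$. Here we use
$\|\na_x\phi_{g_\be}\|\le C\tau^{-1}\|f\|_N$ and
$\|g_{\be'}\|_{\infty,2}\le C\tau^{-3/2}\|f\|_m$.

If $|\be|=N$, then $m=N$ and $|\be'|\le1$, so
$\|g_{\be'}\|_{\infty,2}\le C\tau^{-3/2}\|f\|_{N-1}$. Moreover,
$\|\na_x\phi_{g_\be}\|^2\le C\CK_N$ by \eqref{mom}, because
$|k|^2\lr k^{-4}\le|k|\lr k^{-1}$.
\end{proof}

The last case is the one which needs a dissipation rate independent of $\nu$.

\begin{lemma}\label{lem.en}
For $m\in\{N-1,N\}$,
\begin{equation}\label{en}
\frac d{dt}\CE_m+c\CD_m\le C\nu\CB+C\tau^{-\frac32}\|f\|_N(\CE_m+\CD_m)
+C\one_{m=N}\,\tau^{-1}\|f\|_{N-1}^2\CE_N .
\end{equation}
\end{lemma}

\begin{proof}
Put $Y_\al=\CT g_\al-\na_x\phi\cdot\D g_\al$. By \eqref{eq.g},
\begin{equation}\label{Y}
Y_\al=-|\al^2|\nu\theta g_\al-\na_x\phi_{g_\al}\cdot v\sM+\nu Lg_\al+S_\al
+\nu S'_\al+R_\al+\nu X^\al\Ga(f,f).
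\end{equation}
The weight $e^{\phi/2}$ removes the term $\frac12v\cdot\na_x\phi\,g_\al$:
\[
(\CT-\na_x\phi\cdot\na_v)(e^{\phi/2}g_\al)
=e^{\phi/2}\big(\tfrac12\pa_t\phi\,g_\al+Y_\al\big).
\]
The vector field $(v,-\na_x\phi)$ is Lipschitz and divergence free, and
$g_\al Y_\al$ is integrable over bounded time intervals. Integration along
characteristics therefore gives, also when $|\al|=N$,
\begin{equation}\label{id}
\frac d{dt}\iint e^\phi g_\al^2=2\iint g_\al Y_\al
+\iint\big\{\pa_t\phi\,e^\phi g_\al^2+2(e^\phi-1)g_\al Y_\al\big\}.
\end{equation}

The first term on the right is exactly what the linear problem gives for
$\frac d{dt}\|g_\al\|^2$ when $X^\al G$ is replaced by
$R_\al+\nu X^\al\Ga(f,f)$. This replacement does not affect the equation for
$\rho_{g_\al}$, since both expressions have zero density. We may thus integrate
the proof of Lemma \ref{lem.lyap} in $k$, using \eqref{id} in the derivation of
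\eqref{ly1}. We find that $\frac d{dt}\CE_m+c\CD_m-C\nu\CB$ is bounded by a
constant times the sum of the following three quantities.

The first is
\[
\sum_{|\al|\le m}\Big|\iint g_\al\{R_\al+\nu X^\al\Ga(f,f)\}\Big|
\le C\|f\|_m\CR_m+C\tau^{-\frac32}\|f\|_m\CD_m,
\]
where we used Lemma \ref{lem.nl}.

The second comes from the free energy. Since
$G=\D\cdot(f\na_x\phi)+\nu\Ga(f,f)$, the bounds \eqref{Ibound} give
\[
\int\frac{|I_m[\hat f,\hat G]|}{\lr k}\,dk
\le C\|f\|_m\big\{\tau\|f\na_x\phi\|_m+\nu\|\Ga(f,f)\|_{m,-}\big\}.
\]
By Lemma \ref{lem.nl}, this has the same bound as the first.

The third is the sum over $\al$ of the absolute values of the last integral in
\eqref{id}. By \eqref{phi}, \eqref{Y}, \eqref{Sbound} and Lemma \ref{lem.nl}, it
is at most
\[
C\tau^{-\frac32}\|f\|_m\big(\|f\|_m^2+\CD_m\big)+C\|f\|_m\CR_m .
\]

It remains to apply Young's inequality to
$\tau^{-1/2}\|f\|_{N-1}\|f\|_N\CK_N^{1/2}$ and to absorb a small multiple of
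$\CK_N\le\CD_N$.
\end{proof}

The low-frequency term $\CB$ is controlled by the H-theorem.

\begin{lemma}\label{lem.H}
It holds that $\CB(t)\le\|Pf(t)\|^2\le C\|f_0\|^2$.
\end{lemma}

\begin{proof}
Let $\Phi(s)=s\log s-s+1$, so that $0\le\Phi(s)\le(s-1)^2$. We claim that
\[
H(t)=\iint M\Phi(F/M)\,dxdv+\frac12\int\phi\rho\,dx
\]
is nonincreasing. To avoid the zeros of $F$, take $0<\iota<\frac12$ and put
$F_\iota=(F+\iota M)/(1+\iota)$ and $\Lambda=\log(F_\iota/M)$. Then
$|\Lambda|\le C|\log\iota|\,|f|/\sM$, so the integrals below converge. We have
\[
(1+\iota)\CT F_\iota=\na_x\phi\cdot\{(1+\iota)\na_vF_\iota+\iota vM\}
+\nu(1+\iota)^2Q(F_\iota,F_\iota)-\nu\iota\sM Lf .
\]
Multiply by $\Lambda$ and integrate. Use
$\int Q(F_\iota,F_\iota)\Lambda\,dv\le0$ and
$(1+\iota)\int\Lambda\na_vF_\iota\,dv=-\lr{f,v\sM}$. This gives
\[
(1+\iota)\frac d{dt}\iint M\Phi(F_\iota/M)
\le-\int\na_x\phi\cdot\lr{f,v\sM}\,dx
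+C\iota|\log\iota|\,\|f\|\big(\|\na_x\phi\|+\|Lf\|\big).
\]
The first term on the right equals $-\frac12\frac d{dt}\int\phi\rho\,dx$.
Integrating in time and letting $\iota\to0$ proves the claim. In particular,
$H(t)\le H(0)\le C\|f_0\|^2$.

Fix $(t,x)$ and write $Pf=p\sM$. Then $|p|\le C|Pf|_0\lr v^2$, and $|Pf|_0\le1$
by \eqref{KS}. Use $\Phi(s)\ge sy-e^y+1$ with $y=c_0p$, where $c_0>0$ is small:
\[
\int M\Phi(F/M)\,dv\ge c_0|Pf|_0^2-\int M(e^{c_0p}-1-c_0p)\,dv
\ge(c_0-Cc_0^2)|Pf|_0^2 .
\]
Since $\int\phi\rho\,dx\ge0$, the lemma follows.
\end{proof}

\subsection{Global existence}

\noindent{\bf Proof of \eqref{main1} and \eqref{main2}.}
At $t=0$ we have $\|f_0\|_N\le C\eps$. Consider the maximal time interval on
which the solution of Proposition \ref{prop.loc} exists and satisfies
\begin{equation}\label{boot}
\|f(t)\|_{N-1}\le\eta,\qquad \|f(t)\|_N\le\eta\tau^{\frac14}.
\end{equation}
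On this interval, \eqref{tau} gives
\[
\tau^{-\frac32}\|f\|_N\le\eta\tau^{-\frac54}\le C\eta\{\nu+(1+t)^{-\frac54}\},
\qquad \tau^{-1}\|f\|_{N-1}^2\le\eta^2\Big(2\nu+\frac{\tau'}\tau\Big).
\]
Also $\nu\CE_m\le C\CD_m$. Fix $\eta$ small, independently of $\nu$. Then
\eqref{en} implies, for some $c_1>0$,
\[
\frac d{dt}\CE_m+2c_1\nu\CE_m\le C\nu\CB
+\Big\{(1+t)^{-\frac54}+\one_{m=N}\frac{\tau'}{2\tau}\Big\}\CE_m .
\]
By Gronwall's inequality,
\begin{equation}\label{gron}
\|f(t)\|_{N-1}^2+\tau^{-\frac12}\|f(t)\|_N^2
\le Ce^{-2c_1\nu t}\eps^2+C\nu\int_0^te^{-2c_1\nu(t-s)}\CB(s)\,ds .
\end{equation}
By Lemma \ref{lem.H}, the right-hand side is at most $C\eps^2$. If $\eps_0$ is
small, this improves \eqref{boot}.

Lemma \ref{lem.disp} and \eqref{herm} give $\|f\|_{\CH^N}\le C\tau^N\|f\|_N$ and
$\|f\|_{\infty,2}\le C\eps$. So Proposition \ref{prop.loc} continues the
solution past any finite time. The solution is therefore global, and
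\begin{equation}\label{glob}
\sup_{t\ge0}\|f(t)\|_{N-1}\le C\eps .
\end{equation}
Now \eqref{main1} and \eqref{main2} follow from \eqref{dens}. \qed

\subsection{Time decay}

\noindent{\bf Proof of \eqref{main3} and \eqref{main4}.}
Let $N\ge12$. Put $\zeta(t)=e^{-c_1\nu t}+\nu^{3/2}\theta^{3/4}$ and
\[
B(T)=\sup_{0\le t\le T}\Big\{\tau^{\frac{13}{12}}\|\lr{\tau\na_x}^4\rho(t)\|
+\zeta(t)^{-1}\|f(t)\|_{N-1}\Big\}.
\]
The function $B$ is continuous, and $B(0)\le C\eps$. Fix $T$, write $B=B(T)$,
and let $t\le T$. We apply Theorem \ref{thm.lin} with $m=3$,
$G_1=\na_x\phi\cdot\D f$ and $G_2=\Ga(f,f)$.

We first estimate the sources through their $L^1_xL^2_v$ norms. By \eqref{leib}
and Lemma \ref{lem.disp},
\[
s_1(t):=\sup_k|\hat G_1|_3\le C\tau\sum_{|\be|\le3}\|\na_x\phi_{g_\be}\|\,\|f\|_4
\le C\|\lr{\tau\na_x}^4\rho\|\,\|f\|_4 .
\]
By \eqref{dens} and the definition of $B$,
$\|\lr{\tau\na_x}^4\rho\|\le CB\min\{\tau^{-13/12},\zeta\}$. Distinguishing which
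term of $\zeta$ is larger, we get
\begin{equation}\label{s1}
s_1\le CB^2\big\{\tau^{-\frac{13}{12}}e^{-c_1\nu t}+\nu^3\theta^{\frac32}\big\}
\le CB^2\theta^{\frac32}\big\{\nu+(1+t)^{-\frac{13}{12}}\big\}.
\end{equation}
Next, $s_2(t):=\sup_k|\hat G_2|_{3,-}\le C\|f\|_3\|f\|_{3,+}$ by \eqref{bil}.
Since $w\le\lr v$, \eqref{wt} gives
\begin{equation}\label{s2}
\nu s_2^2\le C\nu\min\{\tau,\theta^{-1}\}B^4\zeta^4
\le CB^4\big\{\nu\theta^{-1}e^{-4c_1\nu t}+\nu^6\theta^3\big\}\le CB^4\nu\theta^3 .
\end{equation}
The right-hand sides of \eqref{s1} and \eqref{s2} are integrable in time,
uniformly in $\nu$. Splitting the integrals at $t/2$ shows that, for
$p\in\{0,\frac34,\frac54\}$,
\begin{equation}\label{conv}
\int_0^t\frac{s_1(s)\,ds}{(1+\nu(t-s))^p}
+\Big(\int_0^t\frac{\nu s_2(s)^2\,ds}{(1+\nu(t-s))^{2p}}\Big)^{\frac12}
\le CB^2\theta(t)^p .
\end{equation}

Put $\eps_2=\eps_1+B^2$. Since $\sup_k|\hat f_0|_3\le C\eps_1$, the estimates
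\eqref{lin} and \eqref{conv} with $p=0$ give
\begin{equation}\label{sup}
\lr{\tau k}^3|P\hat f(t,k)|_0\le C\eps_2 .
\end{equation}
For $\si\ge0$ and $i=0,1$, we consider $|k|\le\nu$ and $|k|>\nu$ separately and
use $\nu\tau\le1$ to get
\begin{gather*}
\big\||k|^i\lr{\tau k}^{-3}e^{-r\si}\big\|_{L^2_k}
\le C\tau^{-\frac32-i}(1+\nu\si)^{-\frac34-\frac i2},\\
\|e^{-r\si}\|_{L^2(|k|\le k_0\nu)}\le C\nu^{\frac32}(1+\nu\si)^{-\frac34}.
\end{gather*}
Take the corresponding $L^2_k$ norms in \eqref{lin} and apply \eqref{conv}:
\begin{equation}\label{dec}
\|\na_x^iPf(t)\|\le C\eps_2\tau^{-\frac32-i}\theta^{\frac34+\frac i2}
=C\eps_2\ell^{-\frac32-i},\qquad \CB(t)\le C\eps_2^2\nu^3\theta^{\frac32}.
\end{equation}
Inserting the bound for $\CB$ into \eqref{gron} gives
$\|f(t)\|_{N-1}\le C\eps_2\zeta(t)$.

Finally, let $y=\tau^{1/6}$. Use \eqref{sup} where $\tau|k|\le y$, and use
\eqref{glob} and \eqref{dens} elsewhere:
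\[
\|\lr{\tau\na_x}^4\rho\|^2\le C\eps_2^2\tau^{-3}y^5+C\eps^2y^{-2(N-5)}
\le C\eps_2^2\tau^{-\frac{13}6}.
\]
We have shown that $B(T)\le C\{\eps_1+B(T)^2\}$ for every $T$. By continuity,
$B(T)\le C\eps_1$ when $\eps_0$ is small. This proves \eqref{main3}, and
\eqref{main4} follows from \eqref{dec}. \qed

\subsection{Collisionless limit}

\noindent{\bf Proof of \eqref{main5}.}
The difference $h=f^\nu-f^0$ vanishes at $t=0$ and satisfies
\[
\CT h+\na_x\phi_h\cdot v\sM=\D\cdot(h\na_x\phi^\nu+f^0\na_x\phi_h)
+\nu\{Lf^\nu+\Ga(f^\nu,f^\nu)\}.
\]
Let $\nu t\le1$. By \eqref{glob}, \eqref{phi}, \eqref{bil} and Lemma
\ref{lem.disp}, we have $\|Lf^\nu+\Ga(f^\nu,f^\nu)\|\le C\eps$ and
\begin{gather*}
\|(\phi^\nu,\pa_t\phi^\nu)\|_{L^\infty}+(1+t)\|\na_x\phi^\nu\|_{L^\infty}
\le C\eps(1+t)^{-\frac32},\\
(1+t)\|f^0\|_{\infty,2}+\|\D f^0\|_{\infty,2}\le C\eps(1+t)^{-\frac12}.
\end{gather*}
Regard the equation for $h$ as \eqref{eq.f} with collision frequency zero. Let
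$\CE\sim\|h\|^2$ and $\CK\ge\|\na_x\phi_h\|^2$ be the corresponding functionals
$\CE_0$ and $\CK_0$, formed with the weight $e^{\phi^\nu}$. As in the proof of
Lemma \ref{lem.en}, we use \eqref{id} for the term $\na_x\phi^\nu\cdot\D h$ and
\eqref{Ibound} for the free energy. We obtain
\[
\frac d{dt}\CE+c\CK\le C\eps(1+t)^{-\frac32}\CE
+C\eps(1+t)^{-\frac12}\CK^{\frac12}\CE^{\frac12}+C\eps\nu\CE^{\frac12}.
\]
For small $\eps$, the middle term is at most $c\CK+(1+t)^{-1}\CE$. Hence
\[
\|h(t)\|\le C\eps\nu\int_0^t\Big(\frac{1+t}{1+s}\Big)^{\frac12}ds\le C\eps\,\nu t .
\]
This is the first estimate in \eqref{main5}, and it implies the second for
$t\le\nu^{-1/2}$. For $t\ge\nu^{-1/2}$, each of the two fields is bounded in
$L^2$ by $C\eps\{\nu+(1+t)^{-1}\}\le C\eps\sqrt\nu$, by \eqref{main1} and
\eqref{tau}. The proof of Theorem \ref{thm.main} is complete. \qed

\section{Appendix}

The norm $\|f(t)\|_{\CH^N}$ does not stay small, so we need a local existence
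result which requires smallness only in $L^\infty_xL^2_v$. The construction is
the usual positivity-preserving iteration, as in \cite{Guo02}. Write
$\|f\|_{\CH^N_w}^2=\sum_{|a|+|b|\le N}\|w^{1/2}\pa_x^a\D^bf\|^2$.

\begin{proposition}[local existence]\label{prop.loc}
Let $N\ge5$. There is $\eta_0>0$, independent of $\nu\in[0,1]$, such that the
following holds. Suppose that $f_0\in\CH^N$, $M+\sM f_0\ge0$ and
$\|f_0\|_{\infty,2}\le\eta_0$. Then there is $T>0$, depending only on an upper
bound for $\|f_0\|_{\CH^N}$, such that \eqref{eq.f}-\eqref{eq.G} has a unique
solution $f\in C([0,T];\CH^N)$ with data $f_0$. It satisfies $M+\sM f\ge0$ and
$\nu\int_0^T\|f\|_{\CH^N_w}^2dt<\infty$.
\end{proposition}

\begin{proof}
Write $Q_-(F,G)=\mathfrak r[G]F$. Starting from $F_{(0)}=M$, solve
\[
\big(\CT-\na_x\phi_{(n)}\cdot\na_v+\nu\mathfrak r[F_{(n)}]\big)F_{(n+1)}
=\nu Q_+(F_{(n)},F_{(n)}),\qquad F_{(n+1)}(0)=F_0,
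\]
along characteristics. All iterates are nonnegative. For the perturbations this
reads
\[
\big(\CT-\na_x\phi_{(n)}\cdot\D+\nu\mathfrak r[F_{(n)}]\big)f_{(n+1)}
=-\na_x\phi_{(n)}\cdot v\sM+\nu\mathbf Kf_{(n)}+\nu\Ga_+(f_{(n)},f_{(n)}),
\]
where $\mathbf K=L+\mathfrak r[M]$ is bounded on $L^2_v$ \cite{Grad}. Assume
inductively that, on $[0,T]$,
\[
\|f_{(n)}\|_{\infty,2}\le2\eta_0,\qquad
\sup_t\|f_{(n)}\|_{\CH^N}^2+\nu\int_0^T\|f_{(n)}\|_{\CH^N_w}^2dt\le A_0,
\]
where $A_0$ is a large multiple of $1+\|f_0\|_{\CH^N}^2$. For small $\eta_0$ we
have $\mathfrak r[F_{(n)}]\ge cw$. The equation for $f_{(n)}$ shows that
$\|\pa_t\phi_{(n)}\|_{L^\infty}\le C(A_0)$.

Apply $\pa_x^a\D^b$ with $|a|+|b|\le N$, and use \eqref{id} with the weight
$e^{\phi_{(n)}}$. The commutators with $\CT$ and with the field have total order
at most $N$. By \eqref{herm}, a weight $w$ costs at most one order. Hence, by
\eqref{bil} with $s=0$ and the embedding $H^2_x\subset L^\infty_x$, every
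collision term in which both factors have order at most $N-1$ is bounded in
$L^2$ by the $\CH^N$ norms. In the remaining collision terms, all derivatives
fall on one factor. These are handled by the lower bound on $\mathfrak r$, the
boundedness of $\mathbf K$, and \eqref{bil} with $s=\frac12$. For an energy
$\mathsf E\sim\|f_{(n+1)}\|_{\CH^N}^2$, we obtain
\[
\frac d{dt}\mathsf E+c\nu\|f_{(n+1)}\|_{\CH^N_w}^2
\le C\eta_0\nu\|f_{(n)}\|_{\CH^N_w}^2+C(A_0)(1+\mathsf E).
\]
This reproduces the bound $A_0$ when $\eta_0$ and then $T$ are small. The
equation also gives $\|f_{(n+1)}(t)-f_0\|_{H^2_xL^2_v}\le C(A_0)T$, which
reproduces the bound $2\eta_0$.

The same estimate without derivatives, applied to differences, shows that the
iterates converge in $C([0,T];L^2)$ after reducing $T$. It also gives
uniqueness. The limit inherits the above bounds and the nonnegativity. Each of
its derivatives $g=\pa_x^a\D^bf$ solves a transport equation for which
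\eqref{id} holds. So $g$ is weakly continuous in $L^2$ and has a continuous
weighted norm, and therefore $f\in C([0,T];\CH^N)$.
\end{proof}

\end{document}
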